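\documentclass{amsart}
\usepackage{amssymb,mathrsfs}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand\BB{\mathbb{B}}
\newcommand\EE{\mathbb{E}}
\newcommand\PP{\mathbb{P}}
\newcommand\RR{\mathbb{R}}
\newcommand\TT{\mathbb{T}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\SF{\mathscr{F}}
\newcommand\SH{\mathscr{H}}
\newcommand\SI{\mathscr{I}}
\newcommand\id{\mathrm{id}}
\newcommand\e{\varepsilon}

\begin{document}

\title[Instability of Lagrangian Navier-Stokes trajectories]{Lagrangian Navier-Stokes trajectories in three dimensions: instability and mixing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the particle trajectories of the three-dimensional Navier-Stokes equation, driven by a non-degenerate random force, are exponentially unstable and mix passive scalars exponentially fast, uniformly in the diffusivity. Batchelor's law for the cumulative spectrum follows. The results hold for all Markov Leray solutions, with no regularity assumption, and the rates are bounded below by a power of the viscosity.
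\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{Section1}

In Arnold's description (\cite{Arnold}) a perfect fluid follows a geodesic of the group of volume preserving diffeomorphisms, and the negative curvature of this group suggests that neighbouring trajectories separate exponentially fast. For a viscous fluid one can try to prove such an instability with the help of some randomness, placed either in the trajectories or in the force.

Arnaudon and Cruzeiro (\cite{AC}) make the first choice. They characterize the Navier-Stokes equation by a variational principle for Brownian flows, and on the two-dimensional torus they bound from below the $L^2$ distance between two such flows. Their bounds hold while the flows stay uniformly close, and under a smallness or decay condition on the velocity. For Brownian flows with time-independent coefficients see also \cite{Baxendale}, \cite{DKK}.

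With the second choice the trajectories are those of the fluid itself. Bedrossian, Blumenthal and Punshon-Smith proved that they have a positive Lyapunov exponent (\cite{BBP1}), that they mix exponentially fast (\cite{BBP2}), also uniformly in the diffusivity (\cite{BBP3}), and that Batchelor's law \cite{Batchelor} holds in cumulative form (\cite{BBP4}). These works treat the two-dimensional equation, and in dimension three an equation regularized by hyperviscosity. The extensions \cite{Agresti}, \cite{CZ}, \cite{CR} also concern globally well posed models; see \cite{ACF} for related recent work. For the three-dimensional Navier-Stokes equation one only has Leray's weak solutions, which may be singular and may not be unique. To our knowledge none of the four results was known for them.

We prove all four for the three-dimensional equation, at any viscosity $\nu$. The solution can be any Leray solution with the Markov property, and such solutions exist for all data of finite energy. The rates are at least a fixed power of $\nu$; we know of no earlier bound of this kind, even in dimension two. In the last section we return to the diffusions of \cite{AC} and show that they are unstable at a rate which does not depend on the drift.

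The method is to let the flow act on square integrable functions of two particles. By incompressibility this action is a contraction, however singular the velocity may be. During a short interval of regularity we vary the velocity, keeping its initial and final values fixed. Such variations do not affect the future of a Markov solution, but they displace the particles, and averaging over them gives a strict contraction. The gains from successive intervals multiply, and nothing has to be known about the periods in between.

Several ingredients have predecessors. Spectral gaps in $L^2$ were used for products of random matrices in \cite{Virtser} and, in a Markov setting, in \cite{Goldsheid}. Weighted Poincar\'e inequalities for two particles were used for white-in-time velocities in \cite{Rowan}, \cite{LTZ}. Mixing is deduced from the two-point motion as in \cite{DKK}. Cancelling a perturbation in finite time by a change of measure is a known coupling device (\cite{ATW}), and local regularity was used to study weak Markov solutions in \cite{FR}.

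Let $\TT=\RR^d/2\pi\ZZ^d$, $d\in\{2,3\}$, with its normalized Lebesgue measure, and let $|z|$ be the distance from $z\in\TT$ to $0$. For functions or vector fields of mean zero we put $\|v\|_l^2=\sum_k|k|^{2l}|\hat v(k)|^2$. We denote by $H^l$ the corresponding space of divergence free fields, and by $B(v,w)$ the Leray projection of $v\cdot\nabla w$. The equation is
\begin{equation}\label{NS}
du_t=\left(\nu\Delta u_t-B(u_t,u_t)\right)dt+dW_t,\qquad W_t=\sum_jq_j\,e_j\,\beta_j(t).
\end{equation}
Here $(e_j)$ is an orthonormal basis of $H^0$ with $-\Delta e_j=\mu_j^2e_j$, the $\beta_j$ are independent real Brownian motions, and
\begin{equation}\label{noise}
c_0\,\mu_j^{-\alpha}\le q_j\le c_0^{-1}\mu_j^{-\alpha},\qquad \alpha>3+\frac d2,\qquad c_0>0 .
\end{equation}
We let $Q=\sum_jq_j^2$ and $m=\alpha-1$, so that $H^m\subset C^2$. We assume $0<\nu\le1$; a larger viscosity reduces to $\nu=1$ by scaling.

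\begin{definition}\label{D1}
Let $W$ be a Wiener process as above for a complete filtration $(\SF_t)$. A \emph{Markov Leray solution} is an adapted process $u$ with $\EE\|u_0\|_0^2<\infty$, whose paths are weakly continuous in $H^0$, belong to $L^2_{\rm loc}([0,\infty);H^1)$ and solve \eqref{NS} in the sense of distributions, and which has the following properties for all $s$ in a set $I\subset[0,\infty)$ of full measure containing $0$.
\begin{enumerate}
\item[(i)] For all $t\ge s$,
$$
\EE\Big[\|u_t\|_0^2+2\nu\int_s^t\|u_r\|_1^2\,dr\,\Big|\,\SF_s\Big]\le\|u_s\|_0^2+Q(t-s).
$$
\item[(ii)] Given $u_s$, the process $(u_t)_{t\ge s}$ is independent of $\SF_s$.
\end{enumerate}
\end{definition}

For $d=2$ the unique solution of \eqref{NS} is of this type. For $d=3$, the selection theorem of Flandoli and Romito (\cite{FR}) states that such a solution exists for every $u_0\in H^0$ and every noise with $Q<\infty$.

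Since $u\in L^2_{\rm loc}H^1$, the theory of \cite{DL}, \cite{LL1}, \cite{LL2} applies path by path and gives the following objects. There is a unique Lagrangian flow $g_{s,t}$ of $u$; it is defined almost everywhere and preserves the measure. Its linearization $A_{s,t}(x)$ is defined for almost every $x$ by
$$
\frac d{dt}A_{s,t}(x)=\nabla u_t(g_{s,t}(x))\,A_{s,t}(x),\qquad A_{s,s}=\id,
$$
and has determinant one. For $\kappa\in[0,1]$ and $\theta_s\in L^2$, the equation
\begin{equation}\label{AD}
\partial_t\theta+u\cdot\nabla\theta=\kappa\Delta\theta
\end{equation}
has a unique solution $\theta_t=S^\kappa_{s,t}\theta_s$ in $L^\infty_tL^2_x$. It is the weak limit of the solutions for mollified velocities, and
\begin{equation}\label{energy}
\|\theta_t\|_{L^2}^2+2\kappa\int_s^t\|\nabla\theta_r\|_{L^2}^2\,dr\le\|\theta_s\|_{L^2}^2 .
\end{equation}
The adjoint $P^\kappa_{s,t}$ of $S^\kappa_{s,t}$ solves the backward equation and satisfies the corresponding inequality, and $P^0_{s,t}f=f\circ g_{s,t}$. All these objects are measurable functions of $(u_r)_{s\le r\le t}$ and have the usual composition properties.

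The positive constants $c$, $C$, $K$ depend only on $d$, $\alpha$, $c_0$. The constants $C_*$ may also depend on $\nu$ and $\EE\|u_0\|_0^2$, but never on $\kappa$. All may change from line to line.

\section{The instability theorem}\label{Section2}

\begin{thm}\label{T1}
There is a number $\gamma=c\nu^K>0$ such that every Markov Leray solution has the following properties.
\begin{enumerate}
\item[(a)] Almost surely, for almost every $(x,z)\in\TT\times\RR^d$,
$$
\liminf_{t\to\infty}\frac1t\log|A_{0,t}(x)z|\ge\gamma .
$$
\item[(b)] For each $\kappa\in[0,1]$ there is a random variable $D_\kappa$, with $\EE D_\kappa^2\le C_*$, such that almost surely, for all $t\ge0$ and all $\theta$ of mean zero,
$$
\|S^\kappa_{0,t}\theta\|_{-1}\le D_\kappa\,e^{-\gamma t}\|\theta\|_1 .
$$
\item[(c)] If $\kappa>0$, then moreover
$$
\|S^\kappa_{0,t}\theta\|_0\le D_\kappa\,\kappa^{-1/2}e^{-\gamma t}\|\theta\|_0 .
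$$
\end{enumerate}
\end{thm}

Next let $\phi\ne0$ be a smooth function of mean zero and $\tilde\beta$ a Brownian motion independent of $u$. The scalar fed by the source $\phi\,d\tilde\beta$ is
$$
\theta^\kappa_t=\int_0^tS^\kappa_{s,t}\phi\,d\tilde\beta_s .
$$
Let $\Pi_N$ be the projection on the Fourier modes with $\max_i|k_i|\le N$. Batchelor's prediction is a spectrum proportional to $1/|k|$ up to the wave number $\kappa^{-1/2}$, that is, logarithmic growth of the cumulative spectrum.

\begin{thm}\label{T2}
For every Markov Leray solution there are $N_0$ and $C_*$, which also depend on $\phi$, such that for all integers $N\ge N_0$, all $0\le\kappa\le N^{-2}$ and all $t\ge\log N$,
$$
C_*^{-1}\log N\le\EE\|\Pi_N\theta^\kappa_t\|_0^2\le C_*\log N .
$$
\end{thm}

Both theorems come from one estimate, which we state in two cases.
\begin{enumerate}
\item[(P)] \emph{Pairs of particles.} $\SH$ is the space of functions of mean zero in $L^2(\TT\times\TT)$, and $U_{s,t}=P^\kappa_{s,t}\otimes P^\kappa_{s,t}$.
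\item[(V)] \emph{Tangent vectors.} $\SH=L^2(\TT\times\RR^d)$, and $U_{s,t}F(x,z)=F(g_{s,t}(x),A_{s,t}(x)z)$.
\end{enumerate}
In both cases $U_{s,t}$ is a random contraction of $\SH$, and $U_{s,t}=U_{s,r}U_{r,t}$ for $s\le r\le t$. Expectations of operators are taken in the weak sense, and a norm without index is that of $L^2$ or of operators on $L^2$.

\begin{thm}\label{T3}
There is a number $\gamma_0=c\nu^K>0$ such that, for every Markov Leray solution, in both cases and for all $\kappa\in[0,1]$,
\begin{equation}\label{main}
\|\EE\,U_{s,t}\|\le C_*\,e^{-\gamma_0(t-s)},\qquad s\in I,\quad t\ge s .
\end{equation}
\end{thm}

\begin{remark}
The exponent $K$ given by the proof is far from optimal. All modes must be forced, so we do not recover the two-dimensional results \cite{CR}, \cite{CZ} for degenerate forces. We do not treat arbitrary weak solutions without the Markov property, but see Remark~\ref{R2} for those produced by Leray's approximation.
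\end{remark}

\section{Random diffeomorphisms acting on two particles}\label{Section3}

In case (P) we use the coordinates $x$ and $z=y-x$ for the pair $(x,y)$. A volume preserving $C^1$ diffeomorphism $g$ of $\TT$ induces the measure preserving map
$$
\hat g(x,z)=\big(g(x),\,g(x+z)-g(x)\big)\ \hbox{ in case (P)},
$$
and $\hat g(x,z)=(g(x),Dg(x)z)$ in case (V). Given vector fields $\sigma_1,\dots,\sigma_J$ and $a\in\RR^J$, we write $\sigma^a=\sum_ia_i\sigma_i$.

\begin{definition}\label{D2}
A finite family of smooth divergence free fields is \emph{spanning} if there is $C_\sigma\ge1$ such that, for all $x\in\TT$ and $z\in\TT\setminus\{0\}$, the linear map
$$
L_{x,z}:\RR^J\to\RR^{2d},\qquad a\mapsto\Big(\sigma^a(x),\ \frac{\sigma^a(x+z)-\sigma^a(x)}{|z|}\Big)
$$
has a right inverse of norm at most $C_\sigma$.
\end{definition}

\begin{lemma}\label{L1}
There is a spanning family of trigonometric polynomials of mean zero.
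\end{lemma}

\begin{proof}
Compactify $\TT\setminus\{0\}$ by adding the sphere of directions $e$ at the origin. The maps $L$ extend continuously, by $L_{x,e}a=(\sigma^a(x),D\sigma^a(x)e)$. A smooth divergence free field of mean zero can be given arbitrary values at two distinct points. It can also be given an arbitrary value and an arbitrary traceless derivative at one point, and since $d\ge2$ every vector is the image of $e$ by a traceless matrix. So at each point of the compactified space some finite family makes $L$ onto. By $C^1$ density we can take it trigonometric. Surjectivity is an open condition, and we conclude by compactness.
\end{proof}

For $0<h\le1/4$ and $q=(x,z)\in\TT\times\TT$ with $z\ne0$, define the box
$$
\Lambda(q)=\{(x',z'):\ |x'-x|\le h,\ |z'-z|\le h|z|\},
$$
and let $V_hF(q)$ be the variance of $F$ for the uniform probability on $\Lambda(q)$. The boxes shrink near the diagonal, but a Poincar\'e inequality still holds.

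\begin{lemma}\label{L2}
For all $F\in L^2(\TT\times\TT)$,
$$
\Big\|F-\int F\Big\|^2\le Ch^{-4d}\int V_hF(q)\,dq .
$$
\end{lemma}

\begin{proof}
Let $n=\lceil2\pi\sqrt d/h\rceil$. Cut the $x$-torus into cubes of side $\pi/n$. For $j\ge0$, cut the shell $\{2^{-j-1}\pi\le\max_i|z_i|\le2^{-j}\pi\}$ into cubes of side $2^{-j-1}\pi/n$. The products of these cubes are the cells of generation $j$. There are at most $Cn^{2d}$ of them, and each has measure $v_j=2^{-jd}v_0$. Two cells are adjacent if their closures meet; their generations then differ by at most one.

Let $\Gamma$ have generation $j$ and let $\Gamma'$ be adjacent to it. For every $q\in\Gamma$ the box $\Lambda(q)$ contains $\Gamma\cup\Gamma'$ and has measure at most $Cv_j$. Put $\omega(\Gamma)=\int_\Gamma V_hF$. Averaging over $q\in\Gamma$ we get $\inf_{\lambda\in\RR}\int_{\Gamma\cup\Gamma'}|F-\lambda|^2\le C\omega(\Gamma)$. Hence, with $F_\Gamma$ the mean of $F$ on $\Gamma$,
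\begin{equation}\label{cell}
\int_\Gamma|F-F_\Gamma|^2+v_j|F_\Gamma-F_{\Gamma'}|^2\le C\omega(\Gamma).
\end{equation}

Let $\omega_j$ be the sum of $\omega(\Gamma)$ over generation $j$, and fix a cell $\Gamma_0$ of generation $0$. A cell $\Gamma$ of generation $j$ is joined to $\Gamma_0$ by a chain of distinct adjacent cells of generations at most $j$. By \eqref{cell} and the Cauchy-Schwarz inequality in each generation,
$$
|F_\Gamma-F_{\Gamma_0}|\le Cn^d\sum_{i\le j}(\omega_i/v_i)^{1/2}.
$$
Consequently
$$
\sum_\Gamma|\Gamma|\,|F_\Gamma-F_{\Gamma_0}|^2\le Cn^{4d}\sum_j\Big(\sum_{i\le j}2^{-(j-i)d/2}\omega_i^{1/2}\Big)^2\le Cn^{4d}\sum_i\omega_i .
$$
Together with \eqref{cell} this bounds $\|F-F_{\Gamma_0}\|^2$, which proves the lemma.
\end{proof}

Let $\BB$ be the unit ball of $\RR^J$ and $da$ the uniform probability on it. Differences of diffeomorphisms close to the identity are regarded as maps from $\TT$ to $\RR^d$, and $\|f\|_{C^1}=\max(\sup|f|,\sup|\nabla f|)$.

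\begin{prop}\label{P1}
Let $(\sigma_i)$ be spanning. There are $\eta,c_\sigma>0$, depending only on this family, with the following property. Let $0<\e\le1$ and let $(g^a)_{a\in\BB}$ be volume preserving $C^1$ diffeomorphisms such that
\begin{equation}\label{family}
\|g^0-\id\|_{C^1}\le\tfrac12,\qquad\|g^a-g^{b}-\e\sigma^{a-b}\|_{C^1}\le\eta\,\e\,|a-b| .
\end{equation}
Then in both cases, for all $F,G\in\SH$,
\begin{equation}\label{gap}
\int_\BB\|F\circ\hat g^a-G\|^2\,da\ge c_\sigma\,\e^{4d}\|F\|^2 .
\end{equation}
\end{prop}

\begin{proof}
In this proof constants depend on the family. Take $\eta=1/(8C_\sigma)$ and consider first case (P). Fix $p=(x,z)$ with $z\neq0$ and write $L=L_{x,z}$. By \eqref{family},
$$
\hat g^a(p)=\hat g^0(p)+\e\big(\Phi_1(a),\,|z|\Phi_2(a)\big),\qquad\Phi=(\Phi_1,\Phi_2)=L+\Theta,
$$
where $\Theta(0)=0$ and $\Theta$ is $2\eta$-Lipschitz.

Let $E=(\ker L)^\perp$, a space of dimension $2d$ on which $L$ has an inverse of norm at most $C_\sigma$. Let $a'\in\ker L$ with $|a'|\le1/2$, and let $|w|\le2\eta$. The map
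$$
a''\mapsto(L|_E)^{-1}\big(w-\Theta(a'+a'')\big)
$$
is a contraction of the ball of radius $1/2$ of $E$ into itself. So the image of this ball by $a''\mapsto\Phi(a'+a'')$ contains $\{|w|\le2\eta\}$. As $\Phi$ is $C$-Lipschitz, the preimage of a Borel subset of $\{|w|\le2\eta\}$ has at least $c$ times the measure of that subset. Integrating in $a'$, we see that the law of $\Phi(a)$ dominates a fixed multiple of the Lebesgue measure on $\{|w|\le2\eta\}$.

The second component of $\hat g^0(p)$ has length between $|z|/2$ and $3|z|/2$. Hence, with $h=\eta\e$, the law of $\hat g^a(p)$ dominates a fixed multiple of the uniform probability on $\Lambda(\hat g^0(p))$. It follows that
$$
\int_\BB|F(\hat g^a(p))-G(p)|^2\,da\ge c\,V_hF(\hat g^0(p)).
$$
We integrate in $p$, use that $\hat g^0$ preserves the measure, and apply Lemma~\ref{L2}. For all $F,G\in L^2(\TT\times\TT)$ we obtain
\begin{equation}\label{gap2}
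\int_\BB\|F\circ\hat g^a-G\|^2\,da\ge c_\sigma\e^{4d}\Big(\|F\|^2-\Big(\int F\Big)^2\Big).
\end{equation}
This proves case (P).

In case (V) we may assume by density that $F$ and $G$ are continuous with compact support. Apply \eqref{gap2} to $\lambda^{-d/2}F(x,z/\lambda)$ and $\lambda^{-d/2}G(x,z/\lambda)$, and let $\lambda\to0$. The mean is $O(\lambda^{d/2})$, and $(g^a(x+\lambda z)-g^a(x))/\lambda$ tends to $Dg^a(x)z$. The maps $g^a$ are uniformly bi-Lipschitz, so dominated convergence gives \eqref{gap}.
\end{proof}

The next lemma says that diffusion has little effect unless it dissipates. It is the reason why our estimates are uniform in $\kappa$.

\begin{lemma}\label{L3}
On a flat torus of any dimension, let $b$ be a divergence free field with $\int_0^\delta\|\nabla b_t\|_\infty\,dt\le1$, and let $S^\kappa$ be the solution operator of \eqref{AD} on $[0,\delta]$ for the velocity $b$. Then for all $\kappa\ge0$ and $F\in L^2$,
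$$
\|S^\kappa F-S^0F\|^2\le(1+e^2)\big(\|F\|^2-\|S^\kappa F\|^2\big).
$$
The same holds for the adjoint operators.
\end{lemma}

\begin{proof}
We may assume $F$ smooth. Let $F_t$ be the solution with diffusivity $\kappa$ starting from $F$, and $G_t$ the solution with zero diffusivity such that $G_\delta=F_\delta$. The energy estimates for the gradients give $\|\nabla G_t\|\le e\|\nabla F_\delta\|\le e^2\|\nabla F_t\|$. Since $\frac d{dt}\langle F_t,G_t\rangle=-\kappa\langle\nabla F_t,\nabla G_t\rangle$,
$$
\big|\,\|F_\delta\|^2-\langle F,G_0\rangle\big|\le e^2\kappa\int_0^\delta\|\nabla F_t\|^2dt=\frac{e^2}2\big(\|F\|^2-\|F_\delta\|^2\big).
$$
Now $\langle F,G_0\rangle=\langle S^0F,F_\delta\rangle$ and $\|S^0F\|=\|F\|$, and it remains to expand $\|F_\delta-S^0F\|^2$. The adjoints correspond to the velocity $-b_{\delta-t}$.
\end{proof}

\section{Variations of the velocity with fixed endpoints}\label{Section4}

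From now on $u$ is a Markov Leray solution. Until Section~\ref{Section7}, $(\sigma_i)$ is a fixed family given by Lemma~\ref{L1}.

\subsection{Intervals of regularity}

The two lemmas of this subsection are standard (compare \cite{FR}). We give the proofs because we need the dependence on $\nu$. We use the inequalities
\begin{gather}
\|B(v,w)\|_{l-3/2}\le C\|v\|_l\|w\|_l\quad(1\le l\le m),\qquad\|B(v,w)\|_{m-1}\le C\|v\|_m\|w\|_m,\label{bil}\\
\|e^{\nu t\Delta}v\|_{l+l'}\le C(\nu t)^{-l'/2}\|v\|_l\quad(0\le l'\le2).\label{heat}
\end{gather}

Let $Z_t=\int_0^te^{\nu(t-r)\Delta}dW_r$. For every $\lambda>0$,
$$
\EE\sup_{t\le1}\Big|\int_0^te^{-\lambda(t-r)}d\beta_1(r)\Big|^2\le C\lambda^{-3/4}.
$$
For $\lambda\ge1$ this follows by rescaling time and summing eighth moments over unit intervals. Since $d\le3$, we have $\sum_j\mu_j^{-7/2}<\infty$. So $Z$ is continuous in $H^m$, and there is $R_0=C\nu^{-1/2}\ge1$ such that
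\begin{equation}\label{Z}
\PP\Big(\sup_{t\le1}\|Z_t\|_m<R_0\Big)\ge\frac12 .
\end{equation}
The mild form of \eqref{NS} with initial value $v$ is
\begin{equation}\label{mild}
\tilde u_t=e^{\nu t\Delta}v+Z_t-\SI B(\tilde u,\tilde u)(t),\qquad\SI f(t)=\int_0^te^{\nu(t-r)\Delta}f_r\,dr .
\end{equation}
By \eqref{bil} and \eqref{heat}, for $v\in H^1$ it has a unique maximal solution which is continuous in $H^1$. We call it the strong solution.

\begin{lemma}\label{L4}
Let $s\in I$. On $\{u_s\in H^1\}$, almost surely, $u$ coincides with the strong solution $\tilde u$ started from $u_s$ at time $s$, as long as the latter exists.
\end{lemma}

\begin{proof}
Take $s=0$ and restrict all expectations to $\{\|u_0\|_1<n\}$. Let $\tau$ be the first time at which $\|\tilde u\|_1$ reaches $n$. By (i), the process $\|u_t\|_0^2+2\nu\int_0^t\|u_r\|_1^2dr-Qt$ is a supermartingale along $I$, and its paths are lower semicontinuous. Approximate $t\wedge\tau$ from above by stopping times with finitely many values in $I$. Fatou's lemma shows that the expectation of this process at time $t\wedge\tau$ is at most its initial expectation.

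It\^o's formula applies to $\|\tilde u\|_0^2$ and to $\langle u,\tilde u\rangle$ up to time $\tau$, as one sees by projecting on finitely many modes. Combining the three relations, we get for $w=u-\tilde u$
$$
\EE\|w_{t\wedge\tau}\|_0^2+2\nu\,\EE\int_0^{t\wedge\tau}\|w\|_1^2\,dr\le2\,\EE\int_0^{t\wedge\tau}\langle B(w,w),\tilde u\rangle\,dr .
$$
The last integrand is at most $Cn\|w\|_0^{1/2}\|w\|_1^{3/2}$. The inequalities of Young and Gronwall give $w=0$ up to time $\tau$, and we let $n\to\infty$.
\end{proof}

\begin{lemma}\label{L5}
Let $R_1=(36Q/\nu)^{1/2}$. There are $\delta_0\in(0,1/4]$ and $R\in[R_0,C\nu^{-K}]$ such that for all $s\in I$,
$$
\PP\big(\|u_{s+\delta_0}\|_m\le R\,\big|\,\SF_s\big)\ge\tfrac12\qquad\hbox{on }\ \{\|u_s\|_1\le R_1\}.
$$
\end{lemma}

\begin{proof}
By Lemma~\ref{L4} it suffices to consider \eqref{mild} with $\|v\|_1\le R_1$, on the event in \eqref{Z}. On $C([0,\delta_0];H^1)$ the bilinear map $\SI B$ has norm at most $C\nu^{-3/4}\delta_0^{1/4}$. For $\delta_0=c\nu^5$ the contraction principle gives a solution with $\|\tilde u\|_1\le C\nu^{-1/2}$ on $[0,\delta_0]$.

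Suppose that $\|\tilde u\|_l\le M$ on $[r,\delta_0]$. Put $r'=(r+\delta_0)/2$ and $l'=\min(l+1/4,m)$. Restarting the equation for $\tilde u-Z$ at time $r$, we get on $[r',\delta_0]$
$$
\|\tilde u\|_{l'}\le R_0+C\big(\nu(r'-r)\big)^{-1/8}(M+R_0)+C\nu^{-7/8}M^2 .
$$
After at most $4m$ such steps we reach $H^m$, with a bound polynomial in $1/\nu$.
\end{proof}

\subsection{Contraction over one interval}

For $s<t$ define the random contraction
$$
T_{s,t}=\EE\,[\,U_{s,t}\mid u_s,u_t\,].
$$

\begin{prop}\label{P2}
Let $\delta=c_1\nu^2/R^2$, where $c_1\le1/4$ is a small constant depending only on $d$, $\alpha$, $c_0$. In both cases, for all $\kappa\in[0,1]$ and $s\in I$,
$$
\EE\big[\,\|T_{s,s+\delta}\|\ \big|\ \SF_s\big]\le1-c\,\delta^{16d}\qquad\hbox{on }\ \{\|u_s\|_m\le R\}.
$$
\end{prop}

\begin{proof}
By (ii) we may condition on $u_s$ instead of $\SF_s$. We shift time so that $s=0$, fix $u_0=v$ with $\|v\|_m\le R$, and write $T=T_{0,\delta}$.

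\smallskip
\emph{A functional of the noise.} Let $\e_0>0$. Using a countable dense subset of the unit sphere of $\SH$, choose a Borel function $F$ of the endpoints $(u_0,u_\delta)$ such that $\|F\|=1$ and $\|TF\|^2\ge\|T\|^2-\e_0$. Let $G=TF$. It is also a Borel function of the endpoints, and we take a version with $\|G\|\le1$ everywhere.

For a velocity path $b$ on $[0,\delta]$ let $U[b]$ be the associated operator. With $F$ and $G$ evaluated at $(b_0,b_\delta)$, put
\begin{align}\label{psi}
\begin{split}
\psi(b)&=1-2\langle U[b]F,G\rangle+\|G\|^2\\
&=\big(1-\|U[b]F\|^2\big)+\|U[b]F-G\|^2 .
\end{split}
\end{align}
Then $0\le\psi\le4$ and $\EE\psi(u)=1-\EE\|TF\|^2$.

For a continuous $H^0$-valued path $w$, there is at most one $b\in C([0,\delta];H^m)$ which solves \eqref{NS} with $b_0=v$ and with $w$ in place of $W$. Let $\Psi(w)=\psi(b)$ if it exists, and $\Psi(w)=0$ otherwise. This functional is Borel, because $b\mapsto(b_0,w)$ is a continuous injection between Polish spaces. By Lemma~\ref{L4}, $\Psi(W)\le\psi(u)$ almost surely, so that
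\begin{equation}\label{upper}
\EE\Psi(W)\le1-\EE\|T\|^2+\e_0 .
\end{equation}
We shall bound the left hand side from below.

\smallskip
\emph{The variations.} On $[0,\delta]$ we have
\begin{equation}\label{duh}
\sup_t\|\SI f\|_m\le C(\delta/\nu)^{1/2}\sup_t\|f\|_{m-1},\qquad\|\SI f\|_{L^2H^{m+1}}\le\nu^{-1}\|f\|_{L^2H^{m-1}} .
\end{equation}
Our choice of $\delta$ ensures $R(\delta/\nu)^{1/2}\le c_1^{1/2}$ and $R\delta\le c_1$. In \eqref{mild}, stop $Z$ when $\|Z\|_m$ reaches $R$. The contraction principle gives an adapted solution $\bar u$ on $[0,\delta]$ with $\|\bar u\|_m\le3R$. On the event $\Omega_0$ of \eqref{Z} it solves \eqref{NS}.

Let $\chi(t)=1-t/\delta$. For $a\in\BB$ let $y^a$ solve
\begin{equation}\label{y}
\partial_ty-\nu\Delta y+B(\bar u,y)+B(y,\bar u)+\chi B(y,y)=\sigma^a,\qquad y_0=0 .
\end{equation}
The map $y\mapsto\SI\big(B(\bar u,y)+B(y,\bar u)+\chi B(y,y)\big)$ vanishes at $0$ and is $Cc_1^{1/2}$-Lipschitz on the unit ball of $C([0,\delta];H^m)$. Also $\|\SI\sigma^a(t)-t\sigma^a\|_{m+1}\le C\delta^2|a|$. Hence \eqref{y} has an adapted solution in this ball, $y^0=0$, and
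\begin{equation}\label{ylip}
\sup_{t\le\delta}\|y^a_t-y^b_t-t\sigma^{a-b}\|_m\le Cc_1^{1/2}\,\delta\,|a-b| .
\end{equation}
In particular $\|y^a_t\|_m\le C\delta$, and the second inequality in \eqref{duh} gives
\begin{equation}\label{yreg}
\|y^a\|_{L^2H^{m+1}}\le CR\,\nu^{-1}\delta^{3/2}.
\end{equation}

Define
$$
u^a=\bar u+\chi y^a,\qquad f^a=\chi\sigma^a-\delta^{-1}y^a,\qquad W^a_t=W_t+\int_0^tf^a_r\,dr .
$$
Multiplying \eqref{y} by $\chi$, we see that on $\Omega_0$ the field $u^a$ solves \eqref{NS} with the noise $W^a$. Moreover
\begin{equation}\label{ends}
u^a_0=v,\qquad u^a_\delta=\bar u_\delta\qquad\hbox{for all }a\in\BB .
\end{equation}

\smallskip
\emph{Their cost.} Since $m+1=\alpha$, \eqref{noise} and \eqref{yreg} give
$$
\int_0^\delta\sum_jq_j^{-2}\langle f^a_t,e_j\rangle^2\,dt\le CR^2\nu^{-2}\delta=Cc_1\le1 .
$$
By Girsanov's theorem there is a density $M^a$, with $\EE[1/M^a]\le e$, such that $W^a$ has under $M^a\PP$ the law of $W$. By the Cauchy-Schwarz inequality and $\Psi\le4$,
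\begin{equation}\label{girs}
\EE\Psi(W^a)\le\big(\EE[1/M^a]\ \EE[M^a\Psi(W^a)^2]\big)^{1/2}\le\big(4e\,\EE\Psi(W)\big)^{1/2}.
\end{equation}

\smallskip
\emph{Their effect on the particles.} Let $g^a_t$ be the flow of $u^a$. As $\|u^a\|_{C^2}\le CR$, we have $\|g^a_t-\id\|_{C^1}\le Cc_1$. The difference $X_t=g^a_t-g^b_t$ satisfies
$$
\dot X_t=\big(u^a_t\circ g^a_t-u^a_t\circ g^b_t\big)+\chi(t)\,(y^a_t-y^b_t)\circ g^b_t .
$$
In the $C^1$ norm, the first term is at most $CR\|X_t\|_{C^1}$. By \eqref{ylip} the second differs from $\chi(t)\,t\,\sigma^{a-b}$ by at most $Cc_1^{1/2}\delta|a-b|$. Gronwall's lemma gives $\|X_t\|_{C^1}\le C\delta^2|a-b|$. Since $\int_0^\delta\chi(t)t\,dt=\delta^2/6$, we deduce
$$
\Big\|g^a_\delta-g^b_\delta-\frac{\delta^2}6\sigma^{a-b}\Big\|_{C^1}\le Cc_1^{1/2}\delta^2|a-b| .
$$
For $c_1$ small, $(g^a_\delta)$ therefore satisfies \eqref{family} with $\e=\delta^2/6$.

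We claim that
\begin{equation}\label{compare}
\|F\circ\hat g^a_\delta-G\|^2\le C\psi(u^a).
\end{equation}
In case (V) the norm on the left equals $\psi(u^a)^{1/2}$. In case (P), $U[u^a]$ is the adjoint solution operator on $\TT\times\TT$ for the velocity $(u^a(x),u^a(y))$. The time integral of its Lipschitz norm is at most $Cc_1\le1$. So \eqref{compare} follows from Lemma~\ref{L3} and the second line of \eqref{psi}.

By \eqref{ends}, the functions $F$ and $G$ in \eqref{compare} do not depend on $a$. Proposition~\ref{P1} thus yields, on $\Omega_0$,
$$
\int_\BB\Psi(W^a)\,da=\int_\BB\psi(u^a)\,da\ge c\,\delta^{8d}.
$$
As $\PP(\Omega_0)\ge1/2$, \eqref{girs} gives $\EE\Psi(W)\ge c\,\delta^{16d}$. We insert this in \eqref{upper} and let $\e_0\to0$. Thus $\EE\|T\|^2\le1-c\,\delta^{16d}$, and the proposition follows.
\end{proof}

\section{The two-point motion for large times}\label{Section5}

In this section we prove Theorem~\ref{T3}. Let $r_0<\dots<r_n$ be times which belong to $I$, except possibly the last one. By (ii), given $(u_{r_0},\dots,u_{r_n})$, the restrictions of $u$ to the intervals $[r_{j-1},r_j]$ are independent, and the conditional law of each one depends only on its endpoints. Therefore
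\begin{equation}\label{product}
\EE\,[\,U_{r_0,r_n}\mid u_{r_0},\dots,u_{r_n}]=T_{r_0,r_1}\cdots T_{r_{n-1},r_n}.
\end{equation}

Fix $s\in I$. Choose $\ell\in[1/\nu,2/\nu]$ such that $t_n=s+n\ell$ belongs to $I$ for all $n$; almost every $\ell$ will do. Write
$$
\EE_n=\EE[\,\cdot\mid\SF_{t_n}],\qquad E_n=\|u_{t_n}\|_0^2,\qquad\tau_{n+1}=\|T_{t_n,t_{n+1}}\|,\qquad E_*=2Q/\nu .
$$
For almost every $r\in(t_n,t_{n+1})$, (i) gives $\EE_nE_{n+1}\le\EE_n\|u_r\|_0^2+Q(t_{n+1}-r)$. We average over $r$ and use (i) again, with $\|u\|_0\le\|u\|_1$:
\begin{equation}\label{drift}
\EE_nE_{n+1}\le\frac{E_n+Q\ell}{2\nu\ell}+\frac{Q\ell}2\le\frac12E_n+E_* .
\end{equation}
Taking $s=0$ and using (i) once more, we obtain in particular
\begin{equation}\label{moments}
\sup_{t\ge0}\EE\|u_t\|_0^2\le C_*,\qquad\EE\int_r^t\|u_{r'}\|_1^2\,dr'\le C_*(1+t-r)\quad(0\le r\le t).
\end{equation}

\begin{lemma}\label{L6}
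There is $p=c\nu^K\in(0,1/2]$ such that $\EE_n\tau_{n+1}\le1-p$ on $\{E_n\le8E_*\}$.
\end{lemma}

\begin{proof}
For almost every $r\in(t_n,t_n+\ell/2)$, the times $r$, $r'=r+\delta_0$ and $r'+\delta$ belong to $I$, and they lie in $(t_n,t_{n+1})$. Apply \eqref{product} to $t_n<r'<r'+\delta<t_{n+1}$. All factors being contractions,
$$
\tau_{n+1}\le\EE\big[\,\|T_{r',r'+\delta}\|\ \big|\ u_{t_n},u_{t_{n+1}}\big].
$$
By (ii), Proposition~\ref{P2} and Lemma~\ref{L5},
\begin{equation}\label{block}
\EE_n\tau_{n+1}\le\EE_n\|T_{r',r'+\delta}\|\le1-c\,\delta^{16d}\,\PP\big(\|u_r\|_1\le R_1\,\big|\,\SF_{t_n}\big).
\end{equation}
On $\{E_n\le8E_*\}$, (i) gives $\int_{t_n}^{t_{n+1}}\EE_n\|u_r\|_1^2\,dr\le9Q/\nu^2$. So the average of $\EE_n\|u_r\|_1^2$ over the first half of the interval is at most $18Q/\nu=R_1^2/2$. By Markov's inequality, the average of the probability in \eqref{block} is at least $1/2$. Finally $\delta\ge c\nu^K$ by Lemma~\ref{L5}.
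\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3}]
Let $\lambda=p/(2E_*)$ and $Y_n=1+\lambda E_n$. As $\tau_{n+1}\le1$, \eqref{drift} gives
$$
\EE_n[\tau_{n+1}Y_{n+1}]\le\EE_n\tau_{n+1}+\frac\lambda2E_n+\frac p2 .
$$
If $E_n\le8E_*$, the right hand side is at most $(1-p/2)Y_n$ by Lemma~\ref{L6}. If $E_n>8E_*$, then $\lambda E_n>4p$ and the right hand side is at most
$$
Y_n-\frac38\lambda E_n\le\Big(1-\frac38\cdot\frac{4p}{1+4p}\Big)Y_n\le\Big(1-\frac p2\Big)Y_n .
$$
Since $\tau_1,\dots,\tau_n$ are $\SF_{t_n}$-measurable, induction and \eqref{moments} give
$$
\EE[\tau_1\cdots\tau_n]\le(1-p/2)^n\,\EE Y_0\le C_*e^{-pn/2}.
$$
For $t_n\le t<t_{n+1}$, formula \eqref{product} shows that $\|\EE\,U_{s,t}\|\le\EE[\tau_1\cdots\tau_n]$. As $\ell\le2/\nu$, this proves \eqref{main} with $\gamma_0=p\nu/4$.
\end{proof}

\section{Stretching, mixing and the Batchelor spectrum}\label{Section6}

We take $\gamma=\gamma_0/50$. We drop the index $\kappa$, and denote by $\|S\|_{l\to l'}$ the operator norm from $\|\cdot\|_l$ to $\|\cdot\|_{l'}$ on functions of mean zero.

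\begin{proof}[Proof of Theorem~\ref{T1}]
(a) In case (V), test \eqref{main} on the indicator functions of $\{|z|\le1\}$ and $\{|z|\le e^{\gamma_0n/2}\}$. We get
$$
\EE\,\big|\{(x,z):\ |z|\le1,\ |A_{0,n}(x)z|\le e^{\gamma_0n/2}\}\big|\le C_*e^{-\gamma_0n}e^{d\gamma_0n/4},
$$
which is summable since $d\le3$. By the Borel-Cantelli lemma and homogeneity in $z$, the lower limit along the integers is at least $\gamma_0/2$ almost everywhere. On $[n,n+1]$ the variation of $\log|A_{0,t}(x)z|$ is at most
$$
\xi_n(x)=\int_n^{n+1}|\nabla u_t|(g_{0,t}(x))\,dt .
$$
By incompressibility and \eqref{moments}, $\EE\int\xi_n^2\,dx\le C_*$. So $\sum_n\xi_n^2/n^2<\infty$ and $\xi_n/n\to0$ almost everywhere. This proves (a).

\smallskip
(b) Let $(\varphi_k)_{k\ne0}$ be the real trigonometric orthonormal basis, with $-\Delta\varphi_k=|k|^2\varphi_k$. For $s\in I$ put $f_{kl}(t)=\langle S_{s,s+t}\varphi_k,\varphi_l\rangle$. By \eqref{main} in case (P),
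$$
\EE f_{kl}(t)^2=\big\langle\varphi_k\otimes\varphi_k,\ (\EE\,U_{s,s+t})\,\varphi_l\otimes\varphi_l\big\rangle\le C_*e^{-\gamma_0t}.
$$
Equation \eqref{AD} gives $|f_{kl}'(t)|\le C|l|^2(1+\|u_{s+t}\|_0)$. We also have $\sup_{[n,n+1]}f^2\le\int_n^{n+1}(f^2+2|ff'|)$. With \eqref{moments} this yields
$$
\EE\sup_{[n,n+1]}f_{kl}^2\le C_*|l|^2e^{-\gamma_0n/2}.
$$
By interpolation with $\|S\|_{0\to0}\le1$,
$$
\|S_{s,s+t}\|_{1\to-1}^6\le\|S_{s,s+t}\|_{3\to-3}^2\le\sum_{k,l}|k|^{-6}|l|^{-6}f_{kl}(t)^2 .
$$
Therefore, by Jensen's inequality,
\begin{equation}\label{mix}
\EE\sup_{t\in[n,n+1]}\|S_{s,s+t}\|_{1\to-1}^2\le C_*e^{-\gamma_0n/6},\qquad s\in I .
\end{equation}
Take $s=0$, multiply by $e^{2\gamma(n+1)}$ and sum over $n$. This proves (b).

\smallskip
(c) Let $t\ge2$, $r\le1$ and $\theta_{r'}=S_{r,r'}\theta$. The norm $\|\theta_{r'}\|_0$ is nonincreasing, so
$$
\|\theta_t\|_0^2\le\int_{t-1}^t\|\theta_{r'}\|_{-1}\|\theta_{r'}\|_1\,dr' .
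$$
By the Cauchy-Schwarz inequality and \eqref{energy},
$$
\|S_{r,t}\|_{1\to0}^4\le\frac1{2\kappa}\int_{t-1}^t\|S_{r,r'}\|_{1\to-1}^2\,dr' .
$$
The same argument for the backward equation, on the time interval $[0,1]$, gives
$$
\|S_{0,t}\|_{0\to0}^4\le\frac1{2\kappa}\int_0^1\|S_{r,t}\|_{1\to0}^2\,dr .
$$
Combining these with \eqref{mix}, we get $\EE\|S_{0,t}\|_{0\to0}^8\le C_*\kappa^{-3}e^{-\gamma_0t/6}$. Hence, for all $t\geq0$,
$$
\EE\|S_{0,t}\|_{0\to0}^2\le C_*\kappa^{-1}e^{-\gamma_0t/24}.
$$
This norm is nonincreasing in $t$ and $2\gamma<\gamma_0/24$, so (c) follows by summing over integer times. We take for $D_\kappa$ the larger of the two random constants.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
Constants may now depend on $\phi$. By independence,
\begin{equation}\label{iso}
\EE\|\Pi_N\theta^\kappa_t\|_0^2=\int_0^t\EE\|\Pi_NS_{s,t}\phi\|_0^2\,ds .
\end{equation}
By \eqref{energy} and \eqref{mix}, for almost every $s$ the integrand is at most $C_*\min(1,N^2e^{-\gamma_0(t-s)/6})$. This gives the upper bound.

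For the lower bound we use the logarithmic estimate of Crippa and De Lellis (\cite{CDL}); see \cite{Seis} for its use with diffusion. Suppose first that $u$ is a given smooth field. Let $\mathcal K_N$ be the product of the Fej\'er kernels of degree $N$ in each variable. Let $X$ and $Y$ be the diffusions with generator $\kappa\Delta-u_{t-r}\cdot\nabla$, $0\le r\le t-s$, driven by independent Brownian motions, with initial joint law $\mathcal K_N(x-y)\,dx\,dy$. Each of them is uniformly distributed at all times. Writing $\mathbf E$ for their expectation,
\begin{align*}
\|\Pi_NS_{s,t}\phi\|_0^2&\ge\langle S_{s,t}\phi,\mathcal K_N*S_{s,t}\phi\rangle\\
&=\|\phi\|_0^2-\tfrac12\mathbf E\big(\phi(X_{t-s})-\phi(Y_{t-s})\big)^2 .
\end{align*}
Let $\zeta(z)=\log\big(1+N^2\sum_i(1-\cos z_i)\big)$. Then
$$
|\nabla\zeta(z)|\le C/|z|,\qquad|\Delta\zeta|\le CN^2,\qquad\int\zeta\,\mathcal K_N\le C .
$$
We have $|u(x)-u(y)|\le C|x-y|(u^*(x)+u^*(y))$, where $u^*$ is the maximal function of $|\nabla u|$, and $\|u^*\|_{L^1}\le C\|u\|_1$. As $\kappa N^2\le1$, It\^o's formula gives
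$$
\mathbf E\,\zeta(X_{t-s}-Y_{t-s})\le C+C\int_s^t(1+\|u_r\|_1)\,dr .
$$
Distinguishing whether $\sum_i(1-\cos(x_i-y_i))$ exceeds $1/N$ or not, we see that $(\phi(x)-\phi(y))^2\le C(1+\zeta(x-y))/\log N$. Consequently
\begin{equation}\label{low}
\|\Pi_NS_{s,t}\phi\|_0^2\ge\|\phi\|_0^2-\frac C{\log N}\Big(1+\int_s^t(1+\|u_r\|_1)\,dr\Big).
\end{equation}
Since $\Pi_N$ has finite rank, \eqref{low} extends by mollification to the paths of a Leray solution. By \eqref{moments}, for $N$ large the integrand in \eqref{iso} is at least $\|\phi\|_0^2/2$ whenever $t-s\le C_*^{-1}\log N$. This gives the lower bound.
\end{proof}

\begin{remark}
By Theorem~\ref{T1}(c) a scalar is dissipated in a time of order $\log(1/\kappa)$. Inequality \eqref{low} with $N=\lfloor\kappa^{-1/2}\rfloor$ shows that this order is optimal.
\end{remark}

\begin{remark}\label{R2}
Leray's approximation replaces $B(v,w)$ by $B(\varrho_\e*v,w)$, with $\varrho_\e$ a mollifier. The resulting equation is well posed, its solution satisfies (i) and (ii) at all times, and \eqref{bil} holds uniformly in $\e$. So the proof of \eqref{main} applies to it with the same constants. If these solutions converge in law in $L^2_{\rm loc}([0,\infty)\times\TT)$ along a subsequence, then by uniqueness for \eqref{AD} the matrix elements of $P^\kappa_{s,t}$ converge in law. Hence \eqref{main} in case (P) passes to the limit, and so does \eqref{moments}. Nothing else was used for Theorem~\ref{T1}(b), (c) and Theorem~\ref{T2}. These statements therefore hold for every solution obtained by Leray's scheme, whether or not it is Markov.
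\end{remark}

\section{Lagrangian diffusions with a deterministic drift}\label{Section7}

We now place the randomness in the trajectories. Let $u$ be a deterministic, smooth, time-dependent divergence free field, let $(\sigma_i)$ be any spanning family, and let $g_t$ be the stochastic flow of
\begin{equation}\label{flow}
dg_t=u_t(g_t)\,dt+\sqrt\nu\sum_{i=1}^J\sigma_i(g_t)\circ d\beta_i(t),\qquad g_0=\id .
\end{equation}
In \cite[Section~4]{AC}, $u$ solves the Navier-Stokes equation and the $\sigma_i$ are multiples of the fields $k^\perp\cos k\cdot x$ and $k^\perp\sin k\cdot x$. By Lemma~\ref{L1}, a finite family of such fields is spanning as soon as it contains all the modes below a fixed wave number. We measure the distance between the trajectories issued from the identity and from the translation by $z$ by
$$
\rho_t(z)^2=\int_\TT|g_t(x+z)-g_t(x)|^2\,dx .
$$

\begin{thm}\label{T4}
Let $U_tF=F\circ\hat g_t$. There is $c'>0$, depending only on $(\sigma_i)$, such that for every drift $u$ and in both cases
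$$
\|\EE\,U_t\|\le e^{-c'\nu t}.
$$
Consequently, almost surely and for almost every $(x,z)\in\TT\times\RR^d$,
$$
\liminf_{n\to\infty}\frac1n\log|Dg_n(x)z|\ge\frac{c'\nu}2 .
$$
Moreover, if $z$ is uniformly distributed in a ball of radius $r\le1$ centred at $0$, independently of the flow, then
\begin{equation}\label{sep}
\Big|\,\EE\rho_t(z)^2-\int_\TT|x|^2dx\,\Big|\le Cr^{-d/2}e^{-c'\nu t}.
\end{equation}
\end{thm}

\begin{proof}
A divergence free field $\sigma$ induces a divergence free field $\hat\sigma$ on pairs or on tangent vectors. For a fixed small $\e$, the time-$\e$ flows $g^a$ of the fields $\sigma^a$ satisfy \eqref{family}. Moreover $\|F\circ\hat g^a-F\|\le\e\|\hat\sigma^aF\|$. Proposition~\ref{P1} with $G=F$ therefore gives
\begin{equation}\label{hardy}
\sum_i\|\hat\sigma_iF\|^2\ge2c'\|F\|^2
\end{equation}
for smooth $F\in\SH$.

Take $F\in\SH$ smooth with compact support and let $F_s=\EE[F\circ\hat g_{s,t}]$, where $g_{s,t}$ is the flow of \eqref{flow} started at time $s$. This function is smooth. In case (V) it decays rapidly in $z$ with its derivatives, because the derivatives of the flow and of its inverse have moments of all orders. It solves
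$$
\partial_sF_s+\hat u_sF_s+\frac\nu2\sum_i\hat\sigma_i^2F_s=0 .
$$
The operators $\hat u_s$ and $\hat\sigma_i$ are antisymmetric, so by \eqref{hardy}
$$
\frac d{ds}\|F_s\|^2=\nu\sum_i\|\hat\sigma_iF_s\|^2\ge2c'\nu\|F_s\|^2 .
$$
This proves the first assertion. The second follows as in the proof of Theorem~\ref{T1}(a). For \eqref{sep}, test the estimate in case (P) on $|z|^2$ and on the normalized indicator function of $\{|z|\le r\}$, after subtracting their means.
\end{proof}

The integral in \eqref{sep} is the mean square distance between two independent uniform points. Thus trajectories which start at distance $r$ become completely separated in a time of order at most $\nu^{-1}\log(1/r)$, whatever the drift. By Theorem~\ref{T3}, the same inequality holds for the flow of a Markov Leray solution, with $C_*$ and $\gamma_0$ in place of $C$ and $c'\nu$.

\end{document}
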